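# Chaos and universal dynamics in the Navier–Stokes flow past a rigid body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a viscous incompressible fluid that streams past a fixed rigid body in $\mathbb R^3$, with no-slip boundary conditions and no external force. We show that a suitable shape of the body makes the flow follow any prescribed dissipative finite-dimensional vector field. The error is arbitrarily small, uniformly for all times, on an open set of initial data. In particular, there is a smooth body, diffeomorphic to a ball, past which the flow has positive topological entropy. The proof uses no computer estimates.

## 1. Introduction and main result

Let $K\subset\mathbb R^3$ be a compact body and $\Omega=\mathbb R^3\setminus K$. With the viscosity scaled to one, the flow past $K$ at speed $U>0$ is governed by

$$\partial_tu-\Delta u+(u\cdot\nabla)u+\nabla p=0,\qquad \nabla\cdot u=0\quad\text{on }\Omega,\tag{1.1}$$

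$$u=0\ \text{ on }\partial K,\qquad u\to Ue_1\ \text{ as }|x|\to\infty .\tag{1.2}$$

Ruelle and Takens [15] proposed that such flows become turbulent by developing chaotic finite-dimensional dynamics. Establishing this for the equations of hydrodynamics is among the problems listed by Yudovich [19].

The rigorous results closest to ours rely on an external source. For forced flows, periodic orbits were constructed in [5], and Arioli and Koch [3] proved a Hopf bifurcation on a square. Recently Cadiot [6] obtained a transverse homoclinic orbit, and hence chaos, for Kolmogorov forcing on a torus. These proofs are computer-assisted. Vakulenko [18] realized prescribed dynamics in a Boussinesq model with tailored sources. For flow past a body, the bifurcation theorems of Sazonov [16] and Galdi [8,9] depend on unverified spectral hypotheses. A further obstacle in that setting is that the essential spectrum reaches the origin.

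In (1.1) and (1.2) only the body and the speed can be chosen. We show that this is enough.

**Theorem 1.1.** *Let $V$ be a smooth vector field on $\mathbb R^d$. Let $D$ be a compact domain with smooth boundary, along which $V$ points strictly inward, and let $\delta>0$. Then there exist*

- *a smooth body $K$ diffeomorphic to a ball, a speed $U$, and a steady solution $u_*$ of (1.1), (1.2),*
- *a number $\varepsilon>0$, a point $\rho^*\in\mathbb R^d$, and fields $g_1,\dots,g_d\in C_c^\infty(\mathbb R^3;\mathbb C^3)$,*
- *a continuous map $\bar\rho\mapsto v_{\bar\rho}$ from $D$ to the divergence-free fields in $H^1_0(\Omega)$,*

*with the following property. Define $\Phi_j(u)=\rho_j^*+|\int_\Omega(u-u_*)\cdot g_j|^2$. If $\bar\rho\in D$ and $v_0$ is sufficiently close to $v_{\bar\rho}$, then the solution with $u(0)=u_*+v_0$ is global, and smooth for $t>0$. Moreover, there is a $C^1$ curve $\rho:[0,\infty)\to D$, depending continuously on $v_0$, such that*

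$$|\rho(0)-\bar\rho|<\delta,\qquad \sup_{s\ge0}|\rho'(s)-V(\rho(s))|<\delta,\qquad \sup_{t\ge0}|\Phi(u(t))-\rho(\varepsilon t)|<\delta.\tag{1.3}$$

Suppose that $D$ is a trapping region of a hyperbolic strange attractor. By the shadowing lemma, after a transient, each of these solutions then follows an orbit on the attractor up to a change of time. The resulting complexity is a property of the fluid itself:

**Corollary 1.2.** *There are a smooth body diffeomorphic to a ball, a speed $U$, a ball $B'$, and constants $c,\delta_0>0$ for which the following holds. The problem (1.1), (1.2) has a family of global smooth solutions, bounded in $L^5(B'\cap\Omega)$, that contains for every large $t$ at least $e^{ct}$ members any two of which differ by $\delta_0$ in $L^2(B'\cap\Omega)$ at some time in $[0,t]$. In this sense the flow has positive topological entropy.*

We know of no earlier proof of chaos for an unforced viscous flow past a body. Our bodies are intricate, and nothing is claimed for a sphere or in the plane. The theorem is local in phase space, and it does not assert the existence of an invariant manifold.

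The body is a sparse tree of small ellipsoids. It acts on the fluid like a weak porous medium [2,7,12]. This medium maintains thin jets, each of which amplifies waves of one frequency as they are carried downstream. A weak scatterer at the end of a jet converts the wave into a pressure signal, and a second scatterer turns this signal back into a wave at the start of the jet. Pressure feedback of this kind is a known physical mechanism; see [13]. Here it produces any finite number of neutral modes, and further scatterers prescribe their quadratic interactions. Realizing vector fields through many neutral modes goes back to Poláčik [14] and Vakulenko [18]. The use of quadratic "gates" is in the spirit of Tao [17].

Section 2 formulates rigid and porous bodies as fixed point problems in a common space. Section 3 proves the main results, based on Lemmas 2.1–2.3 and 3.1. The porous body of Lemma 3.1 is constructed in Section 4, and the other three lemmas are proved in Section 5.

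## 2. Fixed point equations

We write $x=(x_1,y)$ and $v=(v_1,v_\perp)$. The Leray projection on $\mathbb R^3$ is $P$. Set $(\operatorname{div}F)_i=\partial_jF_{ji}$ and $B(f,g)=\operatorname{div}(f\otimes g+g\otimes f)$.

Fix $U$ and a ball $B_0$ centered at the origin. A *medium* is either a smooth body $K\subset B_0$ with connected complement, in which case $M=0$, or a continuous field $M$ of nonnegative symmetric matrices supported in $B_0$, in which case $K=\emptyset$. In the second case the Brinkman term $Mu$ is added to the left side of (1.1). Define

$$\mathcal H_K=\{v\in L^6:\nabla v\in L^2,\ \nabla\cdot v=0,\ v=0\text{ on }K\},\qquad \mathcal X=L^{5/2}\cap L^5,\qquad \mathcal Y=L^{5/4}\cap L^{5/2}.$$

Products of functions in $\mathcal X$ belong to $\mathcal Y$. For a tensor $F\in\mathcal Y$, let $v=S(\lambda)F\in\mathcal H_K$ solve

$$(\lambda+U\partial_1-\Delta+M)v=-\operatorname{div}F,\tag{2.1}$$

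tested against compactly supported elements of $\mathcal H_K$. Let $\Lambda$ be the set $\operatorname{Re}\lambda>-(\operatorname{Im}\lambda/U)^2$.

**Lemma 2.1.** *The operator $S(\lambda):\mathcal Y\to\mathcal X$ is well defined and norm continuous for $\operatorname{Re}\lambda\ge0$. It is holomorphic on $\Lambda$, where it maps into $H^1$. It is bounded on the closed right half-plane and on compact subsets of $\Lambda$, and it is $O(|\lambda|^{-1/20})$ for large $\lambda$ with $|\arg\lambda|\le3\pi/4$. These bounds are uniform in the medium. For $w\in\mathcal X$, the operator*

$$\mathcal A(\lambda)\varphi=S(\lambda)(w\otimes\varphi+\varphi\otimes w)$$

*is compact on $\mathcal X$.*

Call $M$ *admissible* if $M=\mu(I+M')$ with $\mu\ge0$ and $|M'|$ below a small absolute constant, which is fixed in Section 5.2.

**Lemma 2.2.** *For admissible $M$ there are smooth bodies $K_j\subset B_0$, diffeomorphic to a ball, with $S_{K_j}\to S_M$ in norm. The convergence is uniform for $\operatorname{Re}\lambda\ge0$ and locally uniform on $\Lambda$. In the same sense, $S_M$ depends continuously on $M\in C^0$.*

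Let $E\in C_c^\infty$ be divergence-free and equal to $e_1$ on $B_0$. Steady solutions $u=Ue_1+w$ are the fixed points in $\mathcal X$ of

$$w=-UE+S(0)(w\otimes w-F_0),\qquad F_0=U(Ue_1\otimes E-\nabla E).\tag{2.2}$$

We call $\lambda$ an *eigenvalue* of $w$ if $I-\mathcal A(\lambda)$ is not invertible. In $\Lambda$ these are the eigenvalues of the linearized equation in $L^2$. At a simple eigenvalue, the residue of

$$\mathcal R(\lambda)=(I-\mathcal A(\lambda))^{-1}S(\lambda)$$

has the form $F\mapsto\ell(F)\psi$, where $\psi$ is the eigenfunction.

We use the Rouché theorem of Gohberg and Sigal [10]. It concerns holomorphic families $A(\lambda)$ of the form identity plus compact that are invertible on a circle. The number of singular points inside the circle, counted with multiplicity, is unchanged by a holomorphic compact perturbation of norm less than $\|A(\lambda)^{-1}\|^{-1}$ on the circle.

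Together with the implicit function theorem, this gives the following. If $0$ is not an eigenvalue, then $w$, its simple eigenvalues in $\Lambda$, and their residues persist under the convergence in Lemma 2.2.

**Lemma 2.3.** *Let $w$ be a steady state of $M$ whose only eigenvalues with $\operatorname{Re}\lambda\ge0$ are finitely many simple, nonzero, imaginary ones. Let $S_{K_j}\to S_M$ as in Lemma 2.2. Denote the perturbed eigenvalues and residues for $K_j$ by $\lambda_n$ and $\ell_n(\cdot)\psi_n$. For large $j$, the solution of the linearized equation for $K_j$ with zero initial data and force $-\operatorname{div}F(t)$ is $\sum_nz_n\psi_n+r$, where*

$$z_n'=\lambda_nz_n+\ell_n(F),\quad z_n(0)=0,\qquad \sup_{[0,t]}\|r\|_{\mathcal X}\le C\sup_{[0,t]}\|F\|_{\mathcal Y}.$$

*The constant $C$ is independent of $j$ and $t$.*

## 3. The associated amplitude equations

Let $\mathcal N\subset\mathbb N_0^{d+1}$ be a finite set of pairwise non-collinear vectors. A *triad* consists of an output $n\in\mathcal N$ and an unordered pair of inputs $a,b\in\pm\mathcal N$ with $a+b=n$.

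A *network* is a set of triads, called *gates*, with two properties for each $n$:

1. Different gates with output $n$ have no input in common, even up to sign.
2. If $a$ and $b$ are, up to sign, inputs of gates with output $n$, and $a+b=n$, then $(a,b,n)$ is a gate.

Quantities with index $-n$ are the complex conjugates of those with index $n$.

**Lemma 3.1.** *Fix a network and complex numbers $c^n_{ab}$ for its gates. Put $c^n_{ab}=0$ for all other triads, and let $\delta'>0$. There exist a speed $U$, a vector $\omega\in\mathbb R^{d+1}$ with rationally independent entries, and a continuous family $M_\tau$ of admissible media, with $\tau$ in a closed polydisc. They have a common steady state $w$, and the following holds.*

(a) *Each $M_\tau$ has simple eigenvalues $\lambda_n(\tau)\in\Lambda$, $n\in\pm\mathcal N$, and no other eigenvalue with $\operatorname{Re}\lambda\ge0$.*

(b) *The range of the continuous map $\tau\mapsto(\lambda_n(\tau))_{n\in\mathcal N}$ contains a neighborhood of $(i\omega\cdot n)_{n\in\mathcal N}$.*

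(c) *For suitably normalized eigenfunctions, $|\ell_n(\psi_a\otimes\psi_b+\psi_b\otimes\psi_a)-c^n_{ab}|<\delta'$ for every triad.*

**Proof of Theorem 1.1.** After a translation we may assume $D\subset(0,\infty)^d$. Choose polynomials

$$p_j(\rho)=\sum_{m\in3\mathbb N_0^d}c_{jm}\rho^m$$

such that $\rho_jp_j$ is uniformly close to $V_j$ on $D$. Let $L$ exceed their degrees.

*The network.* Denote the basis of $\mathbb Z^{d+1}$ by $\mathsf e_0,\dots,\mathsf e_d$. Let $\mathcal N$ consist of these vectors and of the auxiliary vectors

$$\mathsf e_0+m\quad(m\in\mathbb N_0^d,\ 0<|m|\le L),\qquad \mathsf e_1+i\mathsf e_0\quad(i=2,3,4).$$

All of them are primitive and nonnegative, so no two are collinear. Write each auxiliary vector as $n=n'+\mathsf e_i$ with $n'\in\mathcal N$. For small $\eta>0$, consider the system

$$\begin{aligned}
\zeta_n'&=\eta^{-1}(\zeta_{n'}\zeta_{\mathsf e_i}-\zeta_n)\qquad(n\text{ auxiliary}),\\
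\zeta_{\mathsf e_j}'&=\tfrac12\sum_mc_{jm}\,\zeta_{\mathsf e_0+m+\mathsf e_j}\,\bar\zeta_{\mathsf e_0+m}\qquad(1\le j\le d),\\
\zeta_{\mathsf e_0}'&=\tfrac12\big(\zeta_{\mathsf e_0+\mathsf e_1}\bar\zeta_{\mathsf e_1}-\zeta_{4\mathsf e_0+\mathsf e_1}\bar\zeta_{3\mathsf e_0+\mathsf e_1}\big).
\end{aligned}\tag{3.1}$$

Its quadratic terms form a network, because the exponents $m$ are multiples of $3$. Write its linear terms as $d_n\zeta_n$.

Put $\rho_j=|\zeta_{\mathsf e_j}|^2$ and $\zeta^n=\prod_j\zeta_{\mathsf e_j}^{n_j}$. Let $\mathcal D$ be the compact set

$$(\rho_1,\dots,\rho_d)\in D,\qquad|\rho_0-1|\le\sqrt\eta,\qquad|\zeta_n-\zeta^n|\le C_n\eta .$$

On $\mathcal D$ we have

$$\rho_0'=\rho_0\rho_1(1-\rho_0^3)+O(\eta),\qquad \rho_j'=\rho_0\rho_jp_j(\rho)+O(\eta).$$

Choose the constants $C_n$ rapidly increasing in $|n|$, and then $\eta$ small. Then every solution of (3.1) with an additional error of size at most $\eta$ is trapped in $\mathcal D$, and it satisfies $|\rho'-V(\rho)|<\delta$.

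*The body.* Apply Lemma 3.1 to (3.1), with $\delta'$ much smaller than $\eta$. Along a sequence $\varepsilon\to0$, choose $\tau_\varepsilon\to\tau_0$ with $\lambda_n(\tau_\varepsilon)=i\omega\cdot n+\varepsilon d_n$. By Lemma 2.2 there are bodies $K_\varepsilon$ with

$$S_{K_\varepsilon}\to S_{M_{\tau_0}},\qquad \lambda_n=i\omega\cdot n+\varepsilon d_n+O(\varepsilon^2).$$

Lemma 2.3 applies to this sequence. Let $u_*=Ue_1+w$ now denote the steady state of $K_\varepsilon$.

*The solutions.* Given $\bar\rho\in D$, move it slightly into the interior along the flow of $V$. Let $\zeta_{\mathsf e_j}$ be the square roots of its coordinates. Put $\zeta_{\mathsf e_0}=1$, $\zeta_n=\zeta^n$, and

$$v_{\bar\rho}=\varepsilon\sum_{n\in\pm\mathcal N}\zeta_n\psi_n .$$

Let $v^f$ solve the Oseen equations in $\Omega$ with initial value $v_0-v_{\bar\rho}$. The Oseen semigroup is bounded on $H^1_0$, so $\|v^f\|_{\mathcal X}\le\varepsilon^3$ for all times if $v_0$ is close enough to $v_{\bar\rho}$.

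Write $u=u_*+v$. Then $v-v^f$ solves the linearized equation with

$$F=v\otimes v+w\otimes v^f+v^f\otimes w.$$

A local solution in $C([0,t];\mathcal X)$ is obtained by contraction. By Lemma 2.3,

$$v=\varepsilon\sum_{n\in\pm\mathcal N}e^{i\omega\cdot n\,t}\zeta_n(t)\psi_n+O(\varepsilon^2)\quad\text{in }\mathcal X,$$

as long as the $\zeta_n$ stay bounded. During that time,

$$\frac1\varepsilon\frac{d\zeta_n}{dt}=d_n\zeta_n+\sum_{a,b\in\pm\mathcal N}\ell_n(\psi_a\otimes\psi_b)\,e^{i\omega\cdot(a+b-n)t}\zeta_a\zeta_b+O(\varepsilon).$$

The terms with $a+b\ne n$ oscillate, and an integration by parts removes them at the cost of changing $\zeta$ by $O(\varepsilon)$. The new variables, as functions of $\varepsilon t$, solve (3.1) with an error $O(\delta')+o(1)$. Hence they remain in $\mathcal D$, and the solution is global. It is smooth because it lies in the Serrin class $L^\infty_tL^5_x$.

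The eigenfunctions of $M_{\tau_0}$ are linearly independent. Choose test fields dual to them and divide by $\varepsilon$ to obtain $g_1,\dots,g_d$. Then (1.3) holds for small $\varepsilon$. ∎

**Proof of Corollary 1.2.** Embed the suspension of a hyperbolic automorphism of $\mathbb T^2$, with expanding eigenvalue $\nu>1$, into some $\mathbb R^d$. Let $D$ be a tubular neighborhood. Extend the suspension flow to $D$ so that it contracts the fibers and commutes with the projection.

On the universal cover, let $\theta$ be the unstable coordinate and $\mathsf t$ the height. Lengths in the $\theta$-direction are comparable to $\nu^{\mathsf t}|d\theta|$. By (1.3), the lifted projection of $\rho$ satisfies

$$|\mathsf t'-1|\le C\delta,\qquad|\theta'|\le C\delta\nu^{-\mathsf t}.$$

So $\theta$ converges to a limit $\theta_\infty$ that is continuous in $\bar\rho$, and $\nu^{\mathsf t}|\theta-\theta_\infty|\le C\delta$.

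Let $\bar\rho$ run through a short unstable segment, and take $\delta$ much smaller than its length. Then $\theta_\infty$ covers an interval. If the observables $\Phi$ of two such solutions stay close up to time $t$, then so do the lifts. Their limits therefore differ by at most $C\nu^{-\varepsilon t/2}$. This yields at least $c'\nu^{\varepsilon t/2}$ separated solutions. Finally, $\Phi$ is Lipschitz on bounded subsets of $L^2(B'\cap\Omega)$ when $B'$ contains the supports of the $g_j$. ∎

## 4. Construction of the porous body

This section proves Lemma 3.1.

### 4.1. A narrow-band amplifier

For real $W\in C_c^\infty(\mathbb R^2)$ and $k\ne0$, let $P_k$ be the Leray projection at the wavenumber $\xi_1=k$. On $P_kL^2(\mathbb R^2;\mathbb C^3)$ define

$$A_k(W)\varphi=(\Delta_y-k^2)\varphi-P_k\big[ikW\varphi+(\varphi_\perp\cdot\nabla W)e_1\big].$$

This operator generates an analytic semigroup, and its spectrum in $\operatorname{Re}\lambda>-k^2$ is discrete. Let $\sigma(k;W)$ be its spectral bound, an even function of $k$.

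**Lemma 4.1.** *There exist $\mathbf k\in(0,\infty)^{d+1}$ with rationally independent entries, radial profiles $W_n$, and numbers $\beta\ge10\sigma_n>0$ such that, with $k_n=\mathbf k\cdot n$, we have $k_n^2\ge\beta$ and*

$$\sigma(k_n;W_n)=\max_k\sigma(k;W_n)=\sigma_n,\qquad\sigma(jk_a;W_n)\le-\beta\quad(a\in\mathcal N\setminus\{n\},\ j\ge1).$$

**Proof.** *An unstable jet.* The pressure $p(r)e^{ik(x_1-ct)}$ of an inviscid axisymmetric mode satisfies

$$\big(r(W-c)^{-2}p'\big)'=k^2r(W-c)^{-2}p.$$

For $W=1_{r<1}$, matching modified Bessel functions gives $(1-c)^2/c^2=-(I_1K_0/I_0K_1)(k)$; see [4]. This equation has a root with $\operatorname{Im}c>0$. By Hurwitz's theorem the root persists when the jump of $W$ is smoothed. Fix such a $W$.

For the viscous problem with profile $RW$ and eigenvalue $R\lambda$, the azimuthal vorticity satisfies

$$\varpi=(\lambda+ikW-R^{-1}\Delta)^{-1}\mathcal C\varpi,$$

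where $\mathcal C$ is compact. As $R\to\infty$ the resolvent converges strongly for $\operatorname{Re}\lambda>0$, so the product converges in norm (as in [1]). Thus $\sigma(k;RW)>0$ for large $R$.

*Short and long waves.* Let $R$ be bounded. The energy inequality gives $\sigma(k;RW)<0$ for large $|k|$, and for each $k\neq0$ if $R$ is small.

For small $k$, an eigenfunction with $\operatorname{Re}\lambda\ge0$ satisfies

$$\varphi=-(\lambda+k^2-\Delta_y)^{-1}P_kB(RWe_1,\varphi),$$

with $\partial_1=ik$. On the right, the symbol $P(\xi)\xi$ contributes a factor $|k|$, except in the action of $\varphi_\perp$ on the first component. Also, $|k|/(k^2+|\xi_\perp|^2)$ has $L^1$ norm $O(|k\log|k||)$ on the unit disc. So the $L^2$ norms on the support of $W$ obey

$$\|\varphi_\perp\|\le C|k\log|k||\,\|\varphi\|,\qquad\|\varphi_1\|\le C|k\log|k||\,\|\varphi\|+C\|\varphi_\perp\|.$$

This forces $\varphi=0$.

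*The threshold.* Let $R_c>0$ be the infimum of the $R$ for which some $k$ is unstable. The set $\mathcal K=\{k>0:\sigma(k;R_cW)=0\}$ is nonempty and compact. We claim that it is finite.

Otherwise let $k'$ be its smallest accumulation point. Some eigenvalue branch is then a Puiseux series $i\sum c_j(k-k')^{j/q}$ with real $c_j$ for $k>k'$. If only integer powers occur, the branch is imaginary for $k<k'$ too, which contradicts the choice of $k'$. If a fractional power occurs, one of the continuations to $k<k'$ has positive real part, which contradicts the definition of $R_c$.

Take unstable values $R\downarrow R_c$ whose most unstable wavenumbers $k_*$ converge to some $k_c\in\mathcal K$. Choose $\mathbf k$ such that $jk_ak_c/k_n\notin\mathcal K$ for $a\ne n$ and $j\ge1$. By non-collinearity this excludes only countably many hyperplanes. Put

$$W_n(y)=r_nRW(r_ny),\qquad r_n=k_n/k_*.$$

Then $\sigma(k;W_n)=r_n^2\sigma(k/r_n;RW)$. As $R\downarrow R_c$, the numbers $\sigma_n$ tend to zero, while the $\sigma(jk_a;W_n)$ stay below a negative constant. ∎

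### 4.2. The steady flow

We fix a large integer $N$ and then let $U\to\infty$. Set

$$X=x_1/U,\qquad Z=U^N,\qquad H=U^{1/10000},\qquad\gamma=1/100,\qquad k_0=H^{-12}.$$

We use three conventions.

- $A\lesssim B$ means that $A\le C_\epsilon U^\epsilon B$ for every $\epsilon>0$.
- $A\prec B$ means that $A\le U^CB$, with $C$ independent of $N$.
- A quantity is *negligible* if it is $O(U^{-m})$ for every $m$.

All cutoff functions are of Gevrey class $3/2$.

Let $T_n=2N\sigma_n^{-1}\log U$. *Stage $n$* is the interval $[X_n-2,X_n+T_n+3]$ of the $X$-axis. We arrange the stages in $[1,T_*-1]$, separated by gaps of length $40N\beta^{-1}\log U$, so that $T_*=O(N\log U)$. Let $\chi_n$ be supported in stage $n$ and equal to one on $[X_n-1,X_n+T_n+2]$. Put

$$W(X,y)=\sum_n\chi_n(X)W_n(y),\qquad U\mu=-(\partial_X-\Delta_y)W+\bar q .$$

Here $\bar q=\bar C\bar\chi(X)\bar\zeta(y/H)$ is supported in $0\le X\le T_*$, and it equals $\bar C$ for $1\le X\le T_*-1$ and $|y|\le H$. For a large constant $\bar C$, we have $\mu\ge0$ everywhere and $U\mu\ge1$ on this box.

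Let $\bar w$ solve $(\partial_X-\Delta_y)\bar w=\bar q$ and vanish for $X<0$. The heat kernel gives

$$|\bar w|\lesssim1,\qquad|\nabla_y\bar w|\lesssim\min(H^{-1},H/|X|).\tag{4.1}$$

Taking Fourier transforms in the variables $(X,y)$, let $|f|=\|\hat f\|_1+\|\hat f\|_{5/3}$. Let $|f|_*$ be the same norm with the submultiplicative weight $\exp|U\xi_1|^{1/2}$.

**Lemma 4.2.** *The medium $\mu I$ has a steady state $w=(W-\bar w)e_1+w'$ with*

$$|w|_*\lesssim H^2,\qquad|w'|_*\lesssim H^4U^{-1/2},\qquad|w_\perp|_*\lesssim H^4U^{-1}.$$

*Suppose that $\mathbf m(Ue_1+w)=0$ and $\|\hat{\mathbf m}\|_1+\|\hat{\mathbf m}\|_{5/2}\le U^{-2}$. Then $w$ is also a steady state of $\mu I+\mathbf m$, and it has no eigenvalue with $\operatorname{Re}\lambda\ge0$ and $|\operatorname{Im}\lambda|\le k_0U$.*

**Proof.** Let $G_0(\lambda)$ be the multiplier $P(\xi)/s$, where $s=\lambda+iU\xi_1+|\xi|^2$. Put $k=-\operatorname{Im}\lambda/U$ and $\epsilon_k=U^{-1}+|k|^{1/2}$. Since $|s|\ge c(U|\xi_1-k|+|\xi|^2)$,

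$$|\xi|/|s|\le|s|^{-1/2},\qquad|\xi_1|/|s|\le C\big(U^{-1}+|k|^{1/2}|s|^{-3/4}\big).$$

On $\{|s|\le1\}$, the function $|s|^{-\theta}$ lies in $L^p$ if $p\theta<2$. Young's inequality bounds $\widehat{fg}$ in $L^1\cap L^5$ by $C|f||g|$. Finally, $|P_{\perp1}(\xi)|\,|\xi|\le|\xi_1|$. Together these facts give

$$\begin{aligned}
|(G_0\operatorname{div}(f\otimes g))_1|&\le C(\epsilon_k|f||g|+|f_\perp||g|),\\
|(G_0\operatorname{div}(f\otimes g))_\perp|&\le C(\epsilon_k|f||g|+|f_\perp||g_\perp|),\\
|G_0(\mu f)|&\lesssim H^2U^{-1}|f|,
\end{aligned}\tag{4.2}$$

and the same bounds for $|\cdot|_*$.

The steady equation is

$$w=-G_0(0)\big[U\mu e_1+\mu w+\operatorname{div}(w\otimes w)\big].$$

The transform of $U\mu$ is $\lesssim H^2e^{-2|U\xi_1|^{1/2}}(1+|\xi_\perp|)^{-10}$. Moreover, $|P(\xi)e_1-e_1|/|s|\le1/(U|\xi_\perp|)$. Hence the first term on the right equals $(W-\bar w)e_1$, which is $\lesssim H^2$, up to an error $\lesssim H^2/U$.

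In the norm $|f_1|_*+U^{1/2}|f_\perp|_*$, the bilinear term has norm $O(U^{-1/2})$ and the linear term has norm $\lesssim H^2U^{-1/2}$. The contraction mapping theorem yields $w$ and the stated bounds.

For $|k|\le k_0$, the map $\varphi\mapsto-G_0[B(w,\varphi)+(\mu+\mathbf m)\varphi]$ is a contraction in the norm $|\varphi_1|+H^3|\varphi_\perp|$, by (4.2). Any fixed point in $\mathcal X$ has finite norm. Indeed, $\widehat{w\otimes\varphi}\in L^2\cap L^5$, $\xi/s\in L^{7/2}$ and $1/s\in L^{5/3}$ give $\hat\varphi\in L^{7/5}\cap L^{5/3}$, and a second substitution gives $\hat\varphi\in L^1$. Thus $\varphi=0$. ∎

### 4.3. The resolvent at high frequencies

Let $\mathcal Vv=B(w,v)+\mu v$ and $G(\lambda)=(\lambda+U\partial_1-\Delta+P\mathcal V)^{-1}P$. Keep the notation $k=-\operatorname{Im}\lambda/U$.

If $|k|>U^{1/10}$ or $\operatorname{Re}\lambda>U^{1/5}$, then $|s|\ge cU^{1/5}$, and a Neumann series excludes eigenvalues, also for $\mu I+\mathbf m$. So we consider the remaining $\lambda$ with $\operatorname{Re}\lambda\ge0$ and $|k|\ge k_0$, together with the discs $|\lambda+iUk_n|\le1/T_n$.

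Norms now refer to the measure $dX\,dy$, unless stated otherwise. Let $\kappa=U^{\gamma-1}$. A function has *carrier* $c$ if, up to a negligible error, its $x_1$-spectrum lies within $O(\kappa)$ of $c$. Let $\Pi_c$ be a smooth frequency cutoff that equals one for $|\xi_1-c|\le\kappa$ and vanishes for $|\xi_1-c|\ge2\kappa$. We split $G$ into a resonant and a nonresonant part,

$$G^r=G\Pi_k,\qquad G^s=G(1-\Pi_k).$$

On the discs we use $\Pi_{k_n}$ instead, so that both parts are holomorphic. Define

$$\vartheta=x_1+\int_0^X\bar w\,dX',\qquad\mathsf P(x)=\nabla\otimes\nabla\frac1{4\pi|x|}.$$

The function $\mathsf P$ is the kernel of $P$ away from the origin.

**Lemma 4.3.** *The resolvent $G$ exists and has the following properties, up to negligible errors.*

(a) *$G^s:L^2\to H^1$ is bounded, and it changes $x_1$-frequencies by at most $\kappa$. Its norm is $O(U^{-1/2})$ on frequencies at a fixed distance from $k$. The operator $G^s(1-\Pi_0)$ vanishes between sets that are a fixed distance apart in $X$.*

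(b) *The range of $G^r$ has carrier $k$, and $G^r$ vanishes a fixed distance upstream of its source. Between unit intervals at $X'\le X$ in $[0,T_*]$, its norm is $\prec e^{C(X-X')}$.*

(c) *Let $|k-c|=O(\kappa)$, where $c=jk_a$ with a fixed $j\ne0$. Then the norm in (b) is $\lesssim\exp\int_{X'}^X\varrho$, for all $X\ge X'$. Here $\varrho=\sigma_a$ on stage $a$ and $\varrho=-\beta/2$ elsewhere. If $f$ has carrier $c$, then $Gf=e^{ic\vartheta}\varphi$ for $X\le T_*$, where $\varphi$ is the forward solution of*

$$\big(\partial_X+\tilde\lambda-A_c(W(X,\cdot))\big)\varphi=P_c(e^{-ic\vartheta}f),\qquad\tilde\lambda=\lambda+iUc.\tag{4.3}$$

*The error in this formula, measured in $L^\infty_XL^2_y\cap L^2_XH^1_y$, is $\lesssim H^{-1}$ times the stated bound.*

(d) *Let $|k\mp k_n|=O(\kappa)$, and let $f$ be supported in a unit $X$-interval. On the set at $X$-distance at least one from it, and with norms referring to $dx$,*

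$$\|G\Pi_0f-\lambda^{-1}\mathsf P*f\|_{L^{100}}\lesssim U^{-4-1/3}(\|f\|_{L^1}+\|f\|_{L^2}).$$

*The same statements hold for the adjoint, with the direction of $X$ reversed.*

**Proof.** Call a weight $e^{-\theta(X)}$ *slow* if $|\theta'|\le\log^2U$ and the oscillation of $\theta$ is at most $H^{27}$. A multiplier that is of Gevrey class $3/2$ on the scale $\kappa$ in $\xi_1$ has a kernel that decays like $\exp(-c|U^\gamma X|^{2/3})$. It therefore keeps its norm bound, up to a constant, in all slowly weighted spaces.

*Nonresonant data.* Let $\tilde G_0$ be $G_0$ with the frequencies $|\xi_1-k|\le\kappa/4$ smoothly removed. On its support $|s|\ge cU^\gamma$, so $\|\tilde G_0\mathcal V\|\lesssim H^2U^{-\gamma/2}$. By Lemma 4.2, this bound persists with the weight $\exp(\operatorname{dist}(U\xi_1,\Sigma)^{1/2})$, for any set $\Sigma$.

Hence the series $\sum_j(-\tilde G_0\mathcal V)^j\tilde G_0$ converges, and it leaks across a frequency gap of order $\kappa$ only by $\exp(-cU^{\gamma/2})$. It solves the equation with data $(1-\Pi_k)f$ up to an error of this size. At a fixed distance from $k$ we have $|s|\ge c(U+|\xi|^2)$, which gives the bound $U^{-1/2}$.

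For data without frequencies near $0$ we may remove these frequencies from $\tilde G_0$ too. The symbol is then smooth, and the series converges in slowly weighted spaces. Taking $\theta'=\pm\log^2U$ between the two sets gives the last assertion in (a).

*Resonant data.* Take $c$ within $O(\kappa)$ of $k$. Extend the operator to all of $L^2$ by replacing $P\mathcal V$ with $P\mathcal VP$, and likewise for $A_c$. Conjugation by $e^{icx_1}$ turns it into

$$\partial_X+\tilde\lambda-A_c(W-\bar w)+\mathcal E.$$

The remainder $\mathcal E$ contains $\partial_1^2+2ic\partial_1$, the variation of the symbols across the band, and the coefficients $w'$ and $\mu$. Let $\Pi'$ cut off to a sufficiently wide band $|\xi_1|=O(\kappa)$. Then $\Pi'\mathcal E\Pi'$ maps $L^2_XH^1_y$ to $L^2_XH^{-1}_y$ with norm $O(U^{-1/3})$, in all slowly weighted spaces.

By the energy inequality and (4.1), the evolution generated by $A_c(W-\bar w)$ grows at a bounded rate for $0\le X\le H^{26}$. Elsewhere it decays at a rate at least $k_0^2/2$. Choose a slow weight with $\theta'$ exceeding the growth rate by $k_0^2/4$. Duhamel's formula and a Neumann series then solve the equation with $\Pi'\mathcal E\Pi'$ in place of $\mathcal E$, with a weighted bound $H^{O(1)}$.

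Outside the band this equation is nonresonant. The previous argument shows that its solution is confined to the band up to $\exp(H^{27}-cU^{\gamma/2})$, which is negligible. So it solves the true equation up to the same error.

We have now constructed an approximate right inverse. Since $P\mathcal V$ is relatively compact, $G$ exists and agrees with it up to negligible errors. Taking $\theta'=\log^2U$ upstream of the source proves (b).

For (c), conjugate by $\exp(ic\int_0^X\bar w)$. By (4.1) this removes $\bar w$ on $[0,T_*]$, at the cost of commutators with $\Delta_y$ and $P_c$ of size $\lesssim H^{-1}$. By Lemma 4.1, the remaining evolution grows at a rate at most $\sigma_a+\epsilon$ on stage $a$, for any $\epsilon>0$. It decays at a rate at least $\beta-\epsilon$ elsewhere, apart from finitely many transition intervals of unit length. The same Neumann series, with the corresponding weight, proves (c).

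*The zero carrier.* For (d), cut $G_0$ off to $|\xi_1|\le|k|/2$. The result is $P$ composed with convolution by a kernel $m$. This kernel has integral $\lambda^{-1}$, decays rapidly beyond unit distance, and satisfies $\|m\|_1\lesssim U^{-1}$ and $\|\nabla m\|_1\lesssim U^{-1/2}$.

The first term of the Neumann series is $\lambda^{-1}\mathsf P*f$, up to a relative error $O(U^{-1})$. Each further term gains a factor $\lesssim H^2U^{-1/2}$ in every $L^p$ with $1<p<\infty$. Terms beyond the twelfth are therefore small enough.

In each of the others, insert spatial cutoffs between the factors. At least one factor $P$ must then act across a distance $cU$, where it maps $L^{100/99}$ to $L^{100}$ with norm $O(U^{-3+6/100})$. Estimate the preceding factors in $L^{100/99}$ and the following ones in $L^{100}$. This gives (d). ∎

### 4.4. Feedback loops

Let $\Lambda_n$ be an eigenvalue of $A_{k_n}(W_n)$ with real part $\sigma_n$, and let $\varphi_n^*$ be an adjoint eigenfunction. It is a Schwartz function. Since $W_n$ is radial, we may assume that its second component is not identically zero. Choose $f_n\in C_c^\infty(\mathbb R^2)$ with $\langle f_ne_2,\varphi_n^*\rangle=1$.

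Subtracting a gradient makes $\varphi_n^*$ transverse. So there is a symmetric matrix field $\mathbf g_n(y)$, acting on $e_1^\perp$, such that

$$\int(\mathbf g_n\varphi)_2\,dy=\langle\varphi,\varphi_n^*\rangle\qquad(\varphi\in P_{k_n}L^2).$$

We cut it off to $|y|\le H$, at a negligible cost. Fix a bump function $\alpha\ge0$ supported in $(0,1)$.

In the coordinate $X-X_n$, again called $X$, stage $n$ receives an *inlet* and an *emitter*:

$$\begin{aligned}
m_i&=2\operatorname{Re}\big[\tau_nZ^{-1}e^{ik_n\vartheta}\alpha(X)e^{\Lambda_nX}f_n(y)\big]\,e_2\otimes e_2,\\
m_e&=2\operatorname{Re}\big[s_ne^{-ik_n\vartheta}\alpha(X-T_n)e^{-\Lambda_n(X-T_n)}\mathbf g_n(y)\big].
\end{aligned}$$

Here $|\tau_n-1|\le H^{-1/2}$, and $s_n\prec Z^{-1}$ is chosen below. For each input $a$ of each gate with output $n$, the stage also receives a *probe*

$$m_a=2\operatorname{Re}\big[c_aZ^{-1/4}e^{ik_a\vartheta}f_a(X,y)\big]\,e_2\otimes e_2,\qquad|c_a|\lesssim1.$$

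The $f_a$ are fixed test functions whose $X$-supports are disjoint and lie in $(1,2)$. The inlet and the probes form the *entrance* of the stage. Inlets, emitters and probes are all called *scatterers*, and are indexed by $\iota$.

With $u=Ue_1+w$, define

$$Qv=U^{-1}(u_1v-v_1u),\qquad\mathbf m=Q^{\mathsf T}\Big(\sum_\iota m_\iota\Big)Q,\qquad M_\tau=\mu I+\mathbf m.$$

Then $\mathbf mu=0$. The matrix $Q$ differs from the projection onto $e_1^\perp$ by a term of carrier $0$ and size $\lesssim H^2/U$. For large $N$, the medium $M_\tau$ is admissible and Lemma 4.2 applies. It remains to find the eigenvalues in the range of Lemma 4.3.

Put $\mathbf t=\mathbf m(I+G^s\mathbf m)^{-1}$, so that

$$I+G\mathbf m=(I+G^r\mathbf t)(I+G^s\mathbf m).$$

The eigenvalues are thus the $\lambda$ for which $v=-G^r\mathbf tv$ has a nonzero solution. This is a block system for the restrictions $v_\iota$ of $v$ to neighborhoods of the scatterers. Each $v_\iota$ has carrier $k$.

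Expand $\mathbf t$ in powers of $\mathbf m$. Since $G^r$ is bounded by $Z^C$ on the scatterers, only a bounded number of terms matter. Each factor $m_\iota$ shifts the carrier by its own wavenumber $\pm k_\iota$. By Lemma 4.3(a), $G^s$ passes from one scatterer to another only at carrier $0$.

Consequently a block $\mathbf t_{\iota\iota'}$ with $\iota\ne\iota'$ contributes only if $k$ is within $O(\kappa)$ of bounded multiples $jk_\iota$ and $j'k_{\iota'}$. In that case it is $\prec\|m_\iota\|_\infty^{|j|}\|m_{\iota'}\|_\infty^{|j'|}$. The diagonal blocks are $\prec\|m_\iota\|_\infty$.

If $k$ is close to no such multiple, then by Lemma 4.3(b) the system is triangular with small diagonal. There is no eigenvalue.

Now let $|k-jk_n|=O(\kappa)$, where by symmetry $j\ge1$. By rational independence, off-diagonal blocks connect only scatterers with wavenumber $\pm k_n$. These are the inlet $i$ and the emitter $e$ of stage $n$, and certain probes in other stages. By Lemma 4.3(c), the blocks of $G^r$ are

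- $\lesssim Z^2$ from the entrance of stage $n$ to $e$,
- $\prec1$ for all other pairs within one stage,
- $\prec Z^{-10}$ between different stages.

Measure $v_e$ in units of $1$, the $v_\iota$ at the entrance of stage $n$ in units of $Z^{-2+1/20}$, and all other $v_\iota$ in units of $Z^{-1}$. Multiplying the bounds above, every block of $G^r\mathbf t$ becomes $\prec Z^{-1/20}$, except for $G^r_{ei}\mathbf t_{ie}$. That block is $\prec Z^{2-2j}$, so $j\ge2$ gives no eigenvalue.

For $j=1$ the system reduces to

$$v_e=G^rm_iG^sm_ev_e,$$

up to small errors, and we evaluate the right side with Lemma 4.3(c) and (d). The inlet senses only the second component of the velocity. On the $x_1$-axis, $\mathsf P$ is diagonal with $\mathsf P_{22}=-1/(4\pi|x|^3)$. So, up to a relative error $\lesssim H^{-1}$, the operator depends on $v_e=e^{ik_n\vartheta}\varphi$ only through $z(X)=\langle\varphi,\varphi_n^*\rangle$. Along the stage, (4.3) gives

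$$z'=(\Lambda_n-\tilde\lambda)z+\langle\text{source},\varphi_n^*\rangle.$$

The operator induced on $z$ therefore has rank one. Its eigenvalue is

$$h(\tilde\lambda)=\frac{\tau_ns_ne^{\Lambda_nT_n}}{4\pi ik_nU^3Z}\iint\frac{\alpha(X)\alpha(X')\,e^{-\tilde\lambda(T_n+X'-X)}}{(T_n+X'-X)^3}\,dX\,dX'.\tag{4.4}$$

Choose $s_n$ so that $h(0)=\tau_n$. Since $|e^{\Lambda_nT_n}|=Z^2$, we get $|s_n|=U^{3+o(1)}Z^{-1}$. With this choice the operator has norm $\lesssim1$, and its error is $\lesssim H^{-1}$.

Now $h/\tau_n$ is the Laplace transform of a probability density on $[T_n-1,T_n+1]$, and this density is comparable to a fixed bump. Hence, for small $c>0$,

$$|1-h|\ge c'T_n^{-2}$$

on the circle $|\tilde\lambda|=c/T_n$, and outside of it in $\operatorname{Re}\tilde\lambda\ge0$. Inside the circle, $1-h$ has exactly one zero.

By the Rouché theorem there is exactly one eigenvalue in this region. It is simple, and

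$$\lambda_n(\tau)=-iUk_n+(\tau_n-1)/\bar T_n+O(H^{-3/4}),\qquad\bar T_n=-h'(0)/\tau_n=T_n+O(1).$$

This proves Lemma 3.1(a), with $\omega=-U\mathbf k$. Part (b) follows from Brouwer's fixed point theorem.

### 4.5. The quadratic coefficients

With the adjoint eigenfunction normalized by $\langle\psi_n,\psi_n^*\rangle=1$ in $L^2(dx)$, the coefficient in Lemma 3.1(c) is

$$-\langle B(\psi_a,\psi_b),\psi_n^*\rangle.$$

Let $J_c$ be stage $c$ together with the adjacent half gaps; the first and last of these intervals extend to infinity. We estimate the integral on each $J_c$, using a smooth partition of unity. Sizes refer to $H^1$.

*The eigenfunctions.* Normalize $\psi_a$ so that $v_e$ has size $U^{o(1)}Z$. Since $\psi_a=-G\mathbf tv$, we can write

$$\psi_a=q_a+\phi_a+r_a.$$

Here $q_a$ is the part with carrier $0$, $\phi_a$ is the wave generated at the entrance of stage $a$, and $r_a$ is the rest. The block estimates of Section 4.4 and Lemma 4.3 give the following.

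1. $q_a\prec1$ and $r_a\prec1$.
2. $\phi_a\prec Z$. It is $\prec1$ upstream of the midpoint of stage $a$, and $\prec Z^{-5}$ outside $J_a$.
3. For $c\ne\pm a$, $r_a\prec Z^{-1}$ in $J_c$ downstream of the midpoint of stage $c$. Indeed, the only scatterer there has strength $\prec Z^{-1}$, and waves from the entrance have been damped, because $\beta\ge10\sigma_c$.
4. Near the probes of other stages, $\|q_a\|_{L^{100}(dx)}\lesssim U^{3/100}$. On each such probe, the second component of $q_a$ is a nonzero constant, of modulus $U^{o(1)}$, times $1+o(1)$. This constant does not depend on the probes, by Lemma 4.3(d).

The adjoint system is treated in the same way, with the units of entrance and emitter exchanged. We obtain

$$\psi_n^*=q_n^*+\phi_n^*+r_n^*,\qquad q_n^*\prec1.$$

The wave $\phi_n^*\prec Z$ comes from the emitter of stage $n$ and is $\prec Z^{-5}$ outside $J_n$. Outside $J_n$, the remainder $r_n^*$ satisfies items 1 and 3. By the choice of $\mathbf g_n$, from the entrance onward along stage $n$,

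$$\phi_n^*=b_ne^{ik_n\vartheta}e^{-\bar\Lambda_nX}\varphi_n^*(y),\tag{4.5}$$

up to a relative error $\lesssim H^{-1/2}$.

To determine $b_n$, apply the resolvent to a source of carrier $k_n$ at the entrance. The resulting amplitude $z$ at the emitter is the response without feedback, divided by $1-h$. Suppose that the amplitude of $\psi_n$ along the stage is $z_ne^{\Lambda_nX}$, so that $|z_n|=U^{o(1)}Z^{-1}$. Taking the residue gives $\bar b_nz_nU\bar T_n=1+o(1)$. Thus $|b_n|=U^{-1+o(1)}Z$, and to leading order $b_n$ is independent of the probes.

*Outside $J_n$.* The only factors that are not $\prec1$ are $\phi_a$ and $\phi_b$, in the downstream halves of their own intervals. The term with $\phi_a$, $q_b$ and $q_n^*$ is negligible, because the carriers do not add up. Every other term with $\phi_a$ contains a factor $\prec Z^{-1}$. The same holds for $\phi_b$. So the contribution from outside $J_n$ is $\prec1$.

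*Inside $J_n$.* Let $m$ be the sum of the probes of stage $n$. Expand

$$\psi_a=q_a-Gmq_a+GmGmq_a-\cdots,$$

where $q_a$ now stands for the incident field. Expand $\psi_b$ likewise, and expand $\psi_n^*$ starting from $\phi_n^*$. The omitted effects of the inlet, the emitter and $q_n^*$ contribute $\prec1$. Sort the terms by their total degree in $m$.

Terms of degree $0$ and $1$ are negligible, since $k_n$ is neither $0$ nor plus or minus the wavenumber of a probe. Terms of degree at least $3$ are $\prec Z^{1/4}$.

In degree $2$, the term with both factors $m$ on $\psi_n^*$ is negligible. It would require the carrier $k_n$ to be brought to $0$. One probe acting twice cannot do this, by non-collinearity. Two different probes cannot either, by Lemma 4.3(a).

Among the other terms of degree $2$, all but one contain a factor $G^s$ acting at a fixed distance from resonance. That factor gains $U^{-1/2}$. To estimate such a term, use Sobolev's inequality in $y$, Bernstein's inequality in $X$, and item 4. These lose at most $U^{1/10}$, so the term is $\lesssim U^{-1/3}Z^{1/2}$.

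The remaining term pairs $\phi_n^*$ with the resonant waves $G^rmq_a$ and $G^rmq_b$. It is present only if stage $n$ has probes for both $a$ and $b$, that is, only if $(a,b,n)$ is a gate. By Lemma 4.3(c), (4.5), and Ladyzhenskaya's inequality, it equals

$$Z^{1/2}\,C^n_{ab}\,c_ac_b\big(\mathcal T(f_a,f_b)+o(1)\big),\qquad\mathcal T=\int_0^\infty e^{-\Lambda_nX}\langle B(\varphi_a,\varphi_b),\varphi_n^*\rangle\,dX .$$

The constant $C^n_{ab}$ has modulus $U^{o(1)}$ and is independent of the probes. The exponentially decaying function $\varphi_a$ solves

$$\big(\partial_X-A_{k_a}(W_n)\big)\varphi_a=P_{k_a}(f_ae_2),$$

and similarly for $\varphi_b$.

It remains to choose $f_a$ and $f_b$ with $\mathcal T\ne0$. By continuity it suffices to do so for sources concentrated at one value of $X$. Take their profiles to be $F(y)e^{i\nu x_3}$ and $F'(y)e^{-i\nu x_3}$, with $\nu$ large. Then both waves are polarized along $e_2$ and decay like $e^{-\nu^2X}$, up to relative errors $o(1)$ on the time scale $\nu^{-2}$. The remainders generated by $W_n$ are $O(\nu^{-2})$ and decay exponentially. Hence $\nu^2\mathcal T$ converges to a nonzero multiple of

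$$\int FF'\,\partial_2\overline{(\varphi_n^*)_2}\,dy.$$

This integral is nonzero for suitable $F$ and $F'$, because $(\varphi_n^*)_2$ is a nonzero function in $L^2$.

Each probe belongs to exactly one gate. We may therefore choose the numbers $c_a$ so that $C^n_{ab}c_ac_b\mathcal T=c^n_{ab}$ for all gates. For large $N$, every triad then has the coefficient $Z^{1/2}(c^n_{ab}+o(1))$. Dividing all eigenfunctions by $Z^{1/2}$ proves Lemma 3.1(c). ∎

## 5. Remaining estimates

In this section $U$ is fixed, and norms refer to $dx$.

### 5.1. The Oseen problem and a proof of Lemma 2.1

For $\operatorname{Re}\lambda\ge0$, the operator $G_0(\lambda)$ is the Laplace transform of $e^{t(\Delta-U\partial_1)}P$. The derivatives of order $j$ of the kernel of this operator are bounded by $C(|x-Ute_1|^2+t)^{-(3+j)/2}$. Young's inequality gives

$$\|e^{t(\Delta-U\partial_1)}P\operatorname{div}\|_{\mathcal Y\to\mathcal X}\le C\min(t^{-4/5},t^{-11/10}).\tag{5.1}$$

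So $G_0(\lambda)\operatorname{div}:\mathcal Y\to\mathcal X$ is bounded and continuous in $\lambda$. In addition,

$$\int_0^\infty(|x-Ute_1|^2+t)^{-3/2}\,dt\le C(|x|+|y|^2)^{-1},\tag{5.2}$$

and the right side lies in $\mathcal X$ outside any neighborhood of the origin. Let $\mathcal G$ be the space of $H^{-1}$ distributions supported in $\bar B_0$. By (5.2) and Rellich's theorem, $G_0(\lambda)g$ ranges in a compact subset of $\mathcal X$ when $\lambda$ and $g\in\mathcal G$ are bounded.

Let $v$ solve (2.1). On divergence-free test fields, the functional

$$g=(\lambda+U\partial_1-\Delta)v+\operatorname{div}F$$

depends only on the restriction to $B_0$. Divergence-free fields in $H^1(B_0)$ have bounded divergence-free extensions with support in $2B_0$. Hence $g$ is represented by an element of $\mathcal G$, and

$$v=G_0(\lambda)(g-\operatorname{div}F),\qquad\|g\|\le C\big((1+|\lambda|)\|\nabla v\|_2+\|F\|_2\big).\tag{5.3}$$

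The first identity holds because the two sides differ by a polynomial in $L^6$.

Since $\langle g,v\rangle=-\int Mv\cdot\bar v\le0$, Plancherel's theorem gives

$$\operatorname{Re}\lambda\,\|v\|_2^2+\|\nabla v\|_2^2\le\|F\|_2\|\nabla v\|_2.$$

This proves uniqueness. With (5.3) it also gives the uniform bound for bounded $\lambda$.

The numerical range of the Oseen operator of any medium lies outside $\Lambda$. This yields existence, holomorphy and uniform $H^1$ bounds on compact subsets of $\Lambda$. It also yields $\|v\|_2\le C|\lambda|^{-1/2}\|F\|_2$ for large $\lambda$ in the sector, and interpolation with $L^6$ gives the decay in $\mathcal X$. Existence at $\lambda=0$ follows by taking a weak limit.

For compactness of $\mathcal A$, approximate $w$ by test functions. The force in (5.3) then has compact support, and the compactness of $G_0$ applies. Continuity in $\lambda$ is the special case of a constant medium in the next argument. ∎

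### 5.2. Homogenization and a proof of Lemma 2.2

Consider a sequence of media and $\lambda_j\to\lambda$, with $\operatorname{Re}\lambda_j\ge0$. Suppose that

$$F_j\rightharpoonup F\text{ in }\mathcal Y\quad\Longrightarrow\quad S_j(\lambda_j)F_j\rightharpoonup S(\lambda)F\text{ in }\mathcal H_\emptyset.\tag{5.4}$$

By (5.1) and (5.3), the sequence $S_j(\lambda_j)F_j-S(\lambda)F_j$ is precompact in $\mathcal X$. It tends weakly to zero, hence strongly. So (5.4) implies convergence in norm. This convergence is uniform on the half-plane by the decay at infinity, and it extends to $\Lambda$ by Vitali's theorem.

Property (5.4) is clear when $M_j\to M$ uniformly. For bodies we use oscillating test functions, as in [2,7].

*The particles.* By Oberbeck's formula [11], an ellipsoid with semi-axes $1+\epsilon_l$ has principal Stokes resistances

$$6\pi\Big(1+\tfrac15\epsilon_l+\tfrac25\sum_{l'\ne l}\epsilon_{l'}\Big)+O(|\epsilon|^2).$$

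The linear part is invertible, and resistance is proportional to size. So every matrix $\mu(I+M')$ with $\mu>0$ and $M'$ small is the resistance matrix of a nearly spherical ellipsoid. This fixes the constant in the definition of admissibility.

Divide space into cubes of side $r=1/j$ with centers $x_i$. At each $x_i$ with $M(x_i)\ne0$, place an ellipsoid with resistance $r^3M(x_i)$. Its diameter is $O(r^3)$.

Let $\varphi\in C_c^\infty$ be divergence-free. Take the decaying Stokes flow that equals $\varphi(x_i)$ on the $i$-th particle. On the shell $r/4\le|x-x_i|\le r/2$, cut off its vector potential and its pressure, and call the result $c_i$.

Outside the particle, $c_i$ solves the Stokes equations with a force $h_i=O(1)$ supported in the shell. The balance of forces gives

$$\int h_i=-r^3M(x_i)\varphi(x_i).$$

Hence $\sum h_i\rightharpoonup-M\varphi$ in $L^2$. The decay of Stokes flows shows that $\sum c_i$ is bounded in $H^1$ and tends to zero in $W^{1,5/3}$ and in $L^2$.

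The field $\varphi-\sum c_i$ equals $\varphi-\varphi(x_i)$ on the $i$-th particle. Remove these values by cutting off vector potentials on the scale $r^3$, at a total cost $O(r^3)$ in $H^1$. We obtain a divergence-free field $\varphi_j$ that vanishes on all particles.

If $v_j$ vanishes on the particles and $v_j\rightharpoonup v$ in $\mathcal H_\emptyset$, then

$$\int\nabla v_j:\nabla\varphi_j=\int\nabla v_j:\nabla\varphi-\int v_j\cdot\sum_ih_i+o(1)\ \longrightarrow\ \int\nabla v:\nabla\varphi+\int Mv\cdot\varphi .$$

The other terms in (2.1) converge as well. For the force term, this uses $F_j\rightharpoonup F$ in $L^{5/2}$ and $\nabla\varphi_j\to\nabla\varphi$ in $L^{5/3}$.

*Connecting the particles.* Join the particles in a chain by disjoint smooth arcs in $B_0$. We claim that $\varphi_j$ can be approximated in $H^1$ by divergence-free fields that vanish near the particles and the arcs.

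First approximate it by a smooth field that vanishes near the particles. Near an arc, write this field as $\operatorname{curl}\Psi$. After subtracting a gradient, $\Psi$ vanishes along the arc and near its ends. Let $\chi_\epsilon$ be a logarithmic cutoff in the distance to the arc, between $\epsilon^2$ and $\epsilon$. Then

$$\|\operatorname{curl}(\chi_\epsilon\Psi)\|_{H^1}^2=O(1/|\log\epsilon|),$$

and subtracting this field proves the claim.

Carry this out, with error at most $1/j$, for the first $j$ members of a countable dense set of test fields $\varphi$. Let $K_j$ be a smooth regular neighborhood of the chain on which all these approximations vanish. It is diffeomorphic to a ball. Testing (2.1) with the approximations proves (5.4). ∎

### 5.3. Bounds in time and a proof of Lemma 2.3

The poles of $\mathcal R_j$ near the imaginary eigenvalues converge, and there are no other poles in the closed right half-plane for large $j$. Put

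$$\mathcal R^\flat(\lambda)=\mathcal R_j(\lambda)-\sum_n\frac{\psi_n\ell_n}{\lambda-\lambda_n}.$$

This function is holomorphic for $\operatorname{Re}\lambda>0$, continuous up to the axis, and decays at infinity. By shifting the contour in the Laplace inversion, $r$ is obtained from $F$ by the Fourier multiplier $\mathcal R^\flat(i\nu)$ in time. We must bound this multiplier from $L^\infty(\mathbb R;\mathcal Y)$ to $L^\infty(\mathbb R;\mathcal X)$, uniformly in $j$.

Away from $\nu=0$, Lemma 2.1 and Cauchy's estimates give

$$\|\partial_\nu^l\mathcal R^\flat\|\le C_l(1+|\nu|)^{-l-1/20}.$$

So that part of the multiplier has an integrable kernel. It remains to treat a small neighborhood of $\nu=0$, where the pole terms are smooth.

Let $\chi$ be a cutoff function. Call a multiplier $m(\nu)$ *tame* if $\chi(\nu/\epsilon)(m(\nu)-m(0))$ tends to zero as $\epsilon\to0$, in the operator norm on bounded functions of time. Products of tame multipliers are tame. By a Neumann series, so is the inverse near $\nu=0$, if $m(0)$ is invertible.

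The multipliers

$$G_0\operatorname{div}:\mathcal Y\to\mathcal X\cap H^1(B_0),\qquad G_0:\mathcal G\to\mathcal X\cap H^1(B_0)$$

are tame. To see this, split the Laplace integral at a large time. The first part is smooth in $\nu$. The second part has a small norm on bounded functions of time, by (5.1), (5.2), and the pointwise kernel bounds.

Let $v_0\in H^1(B_0)$ be divergence-free. Section 5.1, applied at $\lambda=0$ to an extension of $v_0$, provides a force $g=Jv_0\in\mathcal G$ that annihilates $\mathcal H_K$ and satisfies $v_0+G_0(0)g=0$ on $K$. The linear map $J$ is bounded uniformly in $K$. By uniqueness, the force in (5.3) for small $\nu$ is the solution of

$$g=J\big[-G_0(i\nu)\operatorname{div}F+(G_0(i\nu)-G_0(0))g\big].$$

Hence $S_K$ is tame, uniformly in $K$. The operators $(I-\mathcal A_j(0))^{-1}$ are uniformly bounded, so $\mathcal R_j$ is uniformly tame as well. ∎

## References

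[1] D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. **196**, 415–455 (2022).

[2] G. Allaire, *Homogenization of the Navier–Stokes equations in open sets perforated with tiny holes, I*, Arch. Rational Mech. Anal. **113**, 209–259 (1991).

[3] G. Arioli, H. Koch, *A Hopf bifurcation in the planar Navier–Stokes equations*, arXiv:2009.12762 (2020).

[4] G.K. Batchelor, A.E. Gill, *Analysis of the stability of axisymmetric jets*, J. Fluid Mech. **14**, 529–551 (1962).

[5] J.B. van den Berg, M. Breden, J.-P. Lessard, L. van Veen, *Spontaneous periodic orbits in the Navier–Stokes flow*, J. Nonlinear Sci. **31**, 41 (2021).

[6] M. Cadiot, *The Navier–Stokes equations are chaotic*, arXiv:2612.09214 (2026).

[7] D. Cioranescu, F. Murat, *A strange term coming from nowhere*, in: Topics in the Mathematical Modelling of Composite Materials, Birkhäuser, 45–93 (1997).

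[8] G.P. Galdi, *On bifurcating time-periodic flow of a Navier–Stokes liquid past a cylinder*, Arch. Rational Mech. Anal. **222**, 285–315 (2016).

[9] G.P. Galdi, *A time-periodic bifurcation theorem and its application to Navier–Stokes flow past an obstacle*, arXiv:1507.07903 (2015).

[10] I.C. Gohberg, E.I. Sigal, *An operator generalization of the logarithmic residue theorem and the theorem of Rouché*, Math. USSR Sb. **13**, 603–625 (1971).

[11] J. Happel, H. Brenner, *Low Reynolds Number Hydrodynamics*, Prentice-Hall, 1965.

[12] M. Hillairet, A. Moussa, F. Sueur, *On the effect of polydispersity and rotation on the Brinkman force induced by a cloud of particles on a viscous incompressible flow*, Kinet. Relat. Models **12** (2019).

[13] P. Huerre, P.A. Monkewitz, *Local and global instabilities in spatially developing flows*, Annu. Rev. Fluid Mech. **22**, 473–537 (1990).

[14] P. Poláčik, *High-dimensional ω-limit sets and chaos in scalar parabolic equations*, J. Differ. Equations **119**, 24–53 (1995).

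[15] D. Ruelle, F. Takens, *On the nature of turbulence*, Commun. Math. Phys. **20**, 167–192 (1971).

[16] L.I. Sazonov, *The onset of auto-oscillations in a flow*, Siberian Math. J. **35**, 1202–1209 (1994).

[17] T. Tao, *Finite time blowup for an averaged three-dimensional Navier–Stokes equation*, J. Amer. Math. Soc. **29**, 601–674 (2016).

[18] S. Vakulenko, *Strange attractors for Overbeck–Boussinesq model*, arXiv:1901.01254 (2019).

[19] V.I. Yudovich, *Eleven great problems of mathematical hydrodynamics*, Mosc. Math. J. **3**, 711–737 (2003).
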